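\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{const}{Construction}
\newtheorem{remark}{Remark}

\title{Blocking of Subcubes by Lifted Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least density of a set of vertices which meets every
$d$-dimensional subcube of the $n$-dimensional hypercube, where $n$ is
arbitrarily large compared with $d$. The question arises in Tur\'an theory,
for covering arrays, and in list decoding from erasures. Counting gives the
lower bound $2^{-d}$, while the best previous upper bound known to us is
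$2^{-d/2}d^{O(1)}$. We prove the upper bound $O(d^22^{-d})$, which determines
the exponential order. The construction attaches a subspace to each vertex
and lifts a family of subspaces from a Grassmannian whose size does not depend
on $n$. Over any alphabet of size $v$, it shows that the least density of a
set with at least $\ell$ words in every subcube is asymptotic to
$\ell v^{-d}$ whenever $\ell/d^2\to\infty$. A corresponding bound is proved
for daisies. We close with a table of bounds and some open problems.
\end{abstract}

\section{Introduction}

Let $\Sigma=\{0,1,\ldots,v-1\}$ be an alphabet with $v\ge2$ symbols, and let
$[n]=\{1,\ldots,n\}$. For $n\ge d\ge1$, a \emph{$d$-dimensional subcube} of
$\Sigma^n$ is obtained by prescribing the symbols in $n-d$ coordinates and
leaving the other $d$ coordinates \emph{free}. For $v=2$ these are the
$d$-dimensional faces of the hypercube $Q_n$. The \emph{density} of a set
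$S\subseteq\Sigma^n$ is $|S|/v^n$.

An \emph{$\ell$-fold $d$-blocking set}, where $1\le\ell\le v^d$, is a subset
of $\Sigma^n$ which has at least $\ell$ words in every $d$-dimensional
subcube. Let $\gamma_v(n,d,\ell)$ be the least density of such a set. By
averaging over the last coordinate, this quantity is nondecreasing in $n$, so
we may define
$$
\gamma_v(d,\ell)=\lim_{n\to\infty}\gamma_v(n,d,\ell),\qquad
\gamma(d)=\gamma_2(d,1).
$$

The number $1-\gamma(d)$ is the vertex Tur\'an density of $Q_d$ in the
hypercube. Its study goes back to the case $d=2$ in~\cite{Kos,JE}, and the
general case was taken up in~\cite{GHLS,AKS,JT,BLM}. There is also an edge
version~\cite{AKS}. We write $\gamma^e(d)$ for the limit, as $n\to\infty$, of
the least fraction of the edges of $Q_n$ which includes an edge of every
$d$-dimensional subcube.

The same objects occur under other names. A $1$-fold $d$-blocking set is a
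covering array with $n$ columns and strength $n-d$; see~\cite{KS}. The
complement of an $\ell$-fold $d$-blocking set is a code in which any $d$
erasures leave a list of at most $v^d-\ell$ codewords~\cite{Alon}.

A single layer of a binary subcube is called a daisy~\cite{BLM}. Let $X,Y$ be
disjoint subsets of $[n]$ with $|X|=r-s$ and $|Y|=t\ge s$. The
\emph{$(s,t)$-daisy} with \emph{stem} $X$ on $Y$ consists of the $r$-sets
$X\cup Z$, where $Z\subseteq Y$ and $|Z|=s$. Let $\beta(n,r,s,t)$ be the least
fraction of the $r$-subsets of $[n]$ which includes a member of every
$(s,t)$-daisy, and let $\beta_r(s,t)$ be its limit as $n\to\infty$. Thus
$1-\beta_r(s,t)$ is the Tur\'an density of the daisy. For $r=s$ this is
Tur\'an's problem for complete hypergraphs.

For a long time the best upper bound on $\gamma(d)$ was $1/(d+1)$, and it was
conjectured to be the true value. Ellis, Ivan and Leader~\cite{EIL} disproved
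this by showing that $\gamma(d)$ is exponentially small. Alon~\cite{Alon}
obtained $\gamma(d)\le2^{-d/2}d^{O(1)}$ from their construction. The base of
the exponential was therefore known to lie between $1/2$ and $1/\sqrt2$. In
this paper we show that it is $1/2$. More precisely, for every $v$ and every
$\eps>0$ there is a constant $C$ such that
\begin{equation}\label{eq:main}
\ell v^{-d}\ \le\ \gamma_v(d,\ell)\ \le\ \bigl((1+\eps)\ell+Cd^2\bigr)v^{-d}
\end{equation}
for all $d$ and $\ell$. We also determine $\beta_r(s,t)$ within a factor
$O(t^2)$, uniformly in $r$, when $s$ and $t-s$ are at least $100$.

Our method has a parallel in Etzion's coverings of subspaces~\cite{Etz}. There the
subspaces are divided according to their intersection with a fixed subspace
$V_0$. Those which meet $V_0$ trivially are handled by a lifted code, and the
others by a separate family. We apply a similar division to subspaces which are
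attached to the vertices of the cube by the linear labelings of~\cite{EIL}.
The main new step is Lemma~\ref{lem:images}. It shows that if a daisy avoids
the separate family, then almost all of its members have distinct images in
the quotient by $V_0$.

Section~\ref{sec:known} collects the earlier bounds, and
Section~\ref{sec:concepts} describes liftings and labelings. In
Section~\ref{sec:images} we analyze the images of a daisy. The bounds for
daisies and for subcubes are proved in Sections~\ref{sec:daisy}
and~\ref{sec:cube} and tabulated in Section~\ref{sec:table}. Open problems
are listed in Section~\ref{sec:conclusion}. All vector spaces in the paper
are over $\F_2$, whatever the size of $\Sigma$; in particular, $v$ need not
be a prime power.

\section{Known Bounds}\label{sec:known}

Only the first theorem of this section is needed later; the others are given
for comparison. All words lie in equally many subcubes, and all $r$-sets lie
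in equally many daisies. Double counting therefore gives the \emph{counting
bound}.

\begin{theorem}\label{thm:count}
$\gamma_v(d,\ell)\ge\ell v^{-d}$, \ $\gamma^e(d)\ge(d2^{d-1})^{-1}$, \ and \
$\beta_r(s,t)\ge\binom ts^{-1}$.
\end{theorem}

The binary words whose weight is divisible by $d+1$ form a $d$-blocking set,
so $\gamma(d)\le1/(d+1)$. Kostochka~\cite{Kos}, and independently Johnson and
Entringer~\cite{JE}, proved equality for $d=2$. Alon, Krech and
Szab\'o~\cite{AKS} improved the counting bound by a logarithmic factor.

\begin{theorem}\label{thm:AKS}
$\gamma(d)=\Omega(2^{-d}\log d)$ and $\gamma^e(d)=\Omega(2^{-d}d^{-1}\log d)$.
\end{theorem}

A random set, analyzed with the local lemma, gives
$\gamma_2(n,d,1)=O(2^{-d}d\log n)$. This says nothing about the limit, and
the difficulty of the problem lies in removing the dependence on $n$.

Ellis, Ivan and Leader~\cite{EIL} label the coordinates by random vectors
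over a finite field and select the sets whose labels are linearly dependent.
Their first application was that $\beta_r(2,4)$ does not tend to~$1$, contrary
to a conjecture in~\cite{BLM}. They also proved the following.

\begin{theorem}\label{thm:EIL}
There is a constant $c<1$ such that $\gamma(d)\le c^d$ for all $d$.
\end{theorem}

The strongest form of this bound known to us is due to Alon~\cite{Alon}.

\begin{theorem}\label{thm:Alon}
$\gamma(d)\le2^{-d/2}d^{O(1)}$.
\end{theorem}

More is known when the stem is empty. De Caen~\cite{Caen} proved
$\beta_s(s,t)\ge\binom{t-1}{s-1}^{-1}$. Frankl and R\"odl~\cite{FR} and
Sidorenko~\cite{Sid} obtained, in various ranges of the parameters, upper
bounds on $\beta_s(s,t)$ within a polynomial factor of the counting bound. As
in Sidorenko's argument, we will reduce to a structure of bounded size and
then make a random choice. Our reduction has to work for stems of arbitrary
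size.

\section{Basic Concepts for the Construction}\label{sec:concepts}

We need two ingredients: lifting of subspaces, and a way to turn subsets into
subspaces. Both depend on a positive integer $j$, which will be chosen
independently of $n$ and $r$.

\subsection{Lifting of subspaces}

Let $\cG(m,j)$ be the set of $j$-dimensional subspaces of $\F_2^m$, and put
$\cG=\cG(2j,j)$. For $r\ge0$, let $\pi:\F_2^{2j+r}\to\F_2^{2j}$ delete the
last $r$ coordinates, and let $V_0$ be its kernel. A subspace
$U\in\cG(2j+r,j)$ is \emph{transversal} if $U\cap V_0=\{0\}$. In this case
$\pi(U)\in\cG$, and $U$ is a \emph{lifting} of $\pi(U)$.

If $G$ is a generator matrix of $P\in\cG$, then the liftings of $P$ are the
row spaces of the matrices $[\,G\ A\,]$, where $A$ is any $j\times r$ matrix.
Different matrices $A$ give different liftings.

The lifted codes of~\cite{SKK} have $G=I$, with $A$ in a rank-metric code.
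In~\cite{Etz}, a lifted maximum rank distance code takes care of all
subspaces which meet the corresponding $V_0$ trivially, and the remaining work
concerns the other subspaces. Our division is similar, with two differences. The
matrix $A$ is unrestricted, and the selection is made among the matrices $G$.
Also, $G$ has twice as many columns as rows. The subspaces which meet $V_0$
are then so rare that we can afford to take all of them.

\begin{lemma}\label{lem:lift}
Every member of $\cG$ has exactly $2^{jr}$ liftings. The fraction of members
of $\cG(2j+r,j)$ which are not transversal is less than $2^{-j}$.
\end{lemma}
\begin{proof}
The first claim follows from the description above. For the second, a union
bound over the nonzero vectors of $V_0$ bounds the fraction by
$(2^r-1)(2^j-1)/(2^{2j+r}-1)<2^{-j}$.
\end{proof}

\subsection{From subsets to subspaces}

The following is a version of the labeling in~\cite{EIL}. An
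\emph{$r$-labeling} of $[n]$ is a sequence $g_1,\ldots,g_{n+j}$ of linear
forms on $\F_2^{2j+r}$. For $W\subseteq[n]$, let
$$
N(W)=\bigl\{\xi\in\F_2^{2j+r}:\ g_i(\xi)=0
\text{ for all } i\in W\cup\{n+1,\ldots,n+j\}\bigr\}.
$$
Then $\dim N(W)\ge j+r-|W|$. (The last $j$ forms serve only to avoid a
separate treatment of small $r$.)

An $r$-set $W$ is \emph{regular} if $N(W)$ has dimension $j$ and is
transversal, and \emph{singular} otherwise. The \emph{image} of a regular set
is $h(W)=\pi(N(W))\in\cG$. A \emph{random} labeling has independent uniform
forms.

\begin{lemma}\label{lem:label}
Fix an $r$-set $W$ and take a random $r$-labeling. Then $W$ is singular with
probability less than $2^{1-j}$. Conditional on $W$ being regular, $h(W)$ is
uniform in $\cG$.
\end{lemma}
\begin{proof}
The $r+j$ forms which define $N(W)$ are dependent with probability at most
$\sum_{i=0}^{r+j-1}2^{i-2j-r}<2^{-j}$. Conditional on their independence,
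$N(W)$ is uniform in $\cG(2j+r,j)$, since its distribution is invariant under
the general linear group. Both claims now follow from Lemma~\ref{lem:lift}.
\end{proof}

\section{The Images of a Daisy}\label{sec:images}

In this section we show that the images of the members of a daisy can be
described by a bounded amount of data. We then show that they are almost all
distinct, unless the daisy has many singular members.

An \emph{$(s,t)$-pattern} consists of a linear map
$\phi:\F_2^{j+s}\to\F_2^{2j}$ and linear forms $f_1,\ldots,f_t$ on
$\F_2^{j+s}$. The number of $(s,t)$-patterns is
\begin{equation}\label{eq:patterns}
2^{(j+s)(2j+t)}.
\end{equation}
For a given pattern, we write $K=\ker\phi$ and $\kappa=\dim K$, and we put
$f_I=\sum_{i\in I}f_i$ for $I\subseteq[t]$. A \emph{petal} is an $s$-subset
$Z$ of $[t]$. Let $N_Z=\bigcap_{i\in Z}\ker f_i$. The petal $Z$ is
\emph{regular} if $\dim N_Z=j$ and $N_Z\cap K=\{0\}$, and its \emph{image} is
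then $\phi(N_Z)\in\cG$. Otherwise it is \emph{singular}.

\begin{lemma}\label{lem:pattern}
Fix an $r$-labeling and an $(s,t)$-daisy with stem $X$ on
$Y=\{y_1,\ldots,y_t\}$. If the daisy has a regular member, then there is an
$(s,t)$-pattern with the following property. A petal $Z$ is regular exactly
when $X\cup\{y_i:i\in Z\}$ is regular, and then the two have the same image.
\end{lemma}
\begin{proof}
We have $\dim N(X)\ge j+s$. If the inequality were strict, every member $W$
of the daisy would have $\dim N(W)>j$. So $N(X)$ can be identified with
$\F_2^{j+s}$. Let $\phi$ and $f_i$ be the restrictions of $\pi$ and $g_{y_i}$
to $N(X)$. Then $K=N(X)\cap V_0$ and $N_Z=N(X\cup\{y_i:i\in Z\})$, and the
claim follows.
\end{proof}

For the rest of this section, let $u$ be an integer with
$0\le u<\min\{s,t-s\}$. A pattern has \emph{defect at most $u$} if it
satisfies two conditions.
\begin{itemize}
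\item[(D1)] At most $s+u-1$ of the forms $f_i$ vanish at any given nonzero
vector of $K$.
\item[(D2)] $f_I\ne0$ whenever $1\le|I|\le s-u$.
\end{itemize}

\begin{lemma}\label{lem:defect}
If the number of singular petals is less than both $\binom{s+u}u$ and
$\binom{t-s+u}u$, then the pattern has defect at most $u$. In particular, a
pattern without singular petals has defect at most $0$.
\end{lemma}
\begin{proof}
If $s+u$ of the forms vanish at a nonzero vector of $K$, then every petal
chosen from their indices is singular. If $f_I=0$ and $1\le|I|\le s-u$, then
every petal containing $I$ is singular, and there are at least
$\binom{t-s+u}u$ such petals.
\end{proof}

The next lemma is Plotkin's bound~\cite{Plo} for the code obtained by
evaluating the forms on $K$. Bounds for codes enter the arguments
of~\cite{EIL,Alon} in a similar way. This is the step for which the field must
be small.

\begin{lemma}\label{lem:plotkin}
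If a pattern has defect at most $u$, and $w=\max\{0,2(s+u)-t\}$, then
$\kappa\le w+\log_2(s+u+1)$.
\end{lemma}
\begin{proof}
Let $K'$ be the subspace of $K$ on which $f_1,\ldots,f_w$ vanish, and let
$m=|K'|\ge2^{\kappa-w}$. We may assume $m\ge2$. Put $s'=s+u-w\ge1$. There are
$t-w\ge2s'$ remaining forms, and each vanishes at $m/2-1$ or more nonzero
vectors of $K'$. By (D1), at most $s'-1$ of them vanish at any one such
vector. Hence
$$
2s'(m/2-1)\le(m-1)(s'-1),
$$
which gives $m\le s'+1\le s+u+1$.
\end{proof}

Call a petal $Z$ \emph{bad} if at least one of the following holds, and
\emph{good} otherwise.
\begin{itemize}
\item[(B1)] At least $s-1$ of the forms $f_i$, $i\in Z$, vanish at a common
nonzero vector of $K$.
\item[(B2)] There is a nonempty $D\subseteq[t]$ with $f_D=0$ and
$|D\setminus Z|\le\kappa+1$.
\end{itemize}

\begin{lemma}\label{lem:images}
Good petals are regular and have pairwise distinct images. If the pattern has
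defect at most $u$, and $b=2\kappa+u+2$ satisfies $5b\le s$, then the fraction
of bad petals is at most
$$
\frac b{t-s}+\frac{2^\kappa t^{u+1}}{\binom ts}.
$$
\end{lemma}
\begin{proof}
Let $Z$ be good. Since (B2) fails, the forms indexed by $Z$ are independent.
Since (B1) fails, $N_Z\cap K=\{0\}$. Thus $Z$ is regular.

Suppose that distinct good petals $Z,Z'$ have the same image, so that
$N_Z+K=N_{Z'}+K$. Choose $i\in Z\setminus Z'$. Since (B1) fails for $Z$, the
restrictions to $K$ of the forms indexed by $Z\setminus\{i\}$ span the dual
space of $K$. The restriction of $f_i$ is therefore a sum of at most $\kappa$
of them. In other words, there is a set $I\subseteq Z$ such that $i\in I$,
$|I|\le\kappa+1$, and $f_I$ vanishes on $K$. Now $f_I$ vanishes on $N_Z+K$,
and hence on $N_{Z'}$. It follows that $f_I=f_{I'}$ for some
$I'\subseteq Z'$. The symmetric difference $D=I\triangle I'$ contains $i$,
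satisfies $f_D=0$, and has $D\setminus Z'\subseteq I$. So $Z'$ satisfies
(B2), a contradiction.

A petal which satisfies (B1) is obtained by choosing a nonzero vector of $K$,
then $s-1$ of the forms which vanish at it, and then one more index. By (D1),
the number of these petals is at most
$2^\kappa\binom{s+u-1}{s-1}t\le2^\kappa t^{u+1}$.

Now let $Z$ satisfy (B2) with the set $D$. By (D2) we have $|D|\ge s-u+1$, so
$$
|Z\setminus D|=s-|D|+|D\setminus Z|\le\kappa+u
\qquad\text{and}\qquad |Z\triangle D|\le b-1 .
$$
Let $Z'$ also satisfy (B2), with the set $D'$. If $D=D'$, then
$|Z\triangle Z'|\le2b-2$. If $D\ne D'$, then $f_{D\triangle D'}=0$, and (D2)
gives
$$
|Z\triangle Z'|\ge(s-u+1)-2(b-1)>2b .
$$
In both cases $|Z\triangle Z'|\ne2b$.

Finally, fix a set of $s-b$ indices and $m=\lfloor(t-s+b)/b\rfloor$ pairwise
disjoint $b$-sets outside it. Adding one of these $b$-sets at a time gives $m$
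petals, any two of which have symmetric difference of size $2b$. Apply a
uniformly random permutation of $[t]$. Each of the $m$ resulting petals is
uniformly distributed, and at most one of them satisfies (B2). Hence the
fraction of petals which satisfy (B2) is at most $1/m\le b/(t-s)$.
\end{proof}

\section{On the Value of $\beta_r(s,t)$}\label{sec:daisy}

We begin with a single layer, where the construction has its simplest form.

\begin{const}\label{con:daisy}
Let an $r$-labeling of $[n]$ and a family $\cH\subseteq\cG$ be given. Let
$\cB_1$ consist of the singular $r$-sets. Let $\cB_2$ consist of the regular
$r$-sets $W$ for which $N(W)$ is a lifting of a member of $\cH$. Put
$\cB=\cB_1\cup\cB_2$.
\end{const}

\begin{theorem}\label{thm:daisy}
If $100\le s\le t-100$, $r\ge s$ and $n\ge r-s+t$, then
$$
\beta(n,r,s,t)\le\frac{21\,t\log_2\binom ts}{\binom ts}.
$$
The same bound therefore holds for $\beta_r(s,t)$.
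\end{theorem}
\begin{proof}
Complementation in $[n]$ exchanges $(s,t)$-daisies of $r$-sets with
$(t-s,t)$-daisies of $(n-r)$-sets, so we may assume $s\le t/2$. Put
$$
M=\binom ts,\qquad j=\lceil\log_2M\rceil,\qquad p=10jt/M .
$$
Then $s\le j\le t$. We may assume $p\le1$, since otherwise the claimed bound
exceeds $1$.

Consider an $(s,t)$-pattern without singular petals. By
Lemmas~\ref{lem:defect} and~\ref{lem:plotkin} with $u=0$, we have
$2^\kappa\le s+1$. Since $s\ge100$, this gives $b=2\kappa+2\le s/5$. By
Lemma~\ref{lem:images}, the fraction of bad petals is at most
$1/5+t^2/\binom t3\le1/2$. So the petals have at least $M/2$ distinct images.

Put each member of $\cG$ into $\cH$ independently with probability $p$.
By~\eqref{eq:patterns} there are at most $2^{6jt}$ patterns. The probability
that $\cH$ misses all images of some pattern without singular petals is thus
at most
$$
2^{6jt}(1-p)^{M/2}\le(64e^{-5})^{jt}<1/2 .
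$$
By Markov's inequality, $|\cH|>2p|\cG|$ has probability at most $1/2$. Fix a
family $\cH$ for which neither event occurs.

We claim that, for every $r$-labeling, the family $\cB$ of
Construction~\ref{con:daisy} meets every $(s,t)$-daisy. A daisy with a
singular member meets $\cB_1$. By Lemma~\ref{lem:pattern}, any other daisy
has the same images as some pattern without singular petals, and so it meets
$\cB_2$.

For a random labeling, Lemma~\ref{lem:label} shows that each $r$-set lies in
$\cB$ with probability at most
$$
2^{1-j}+2p\le(2+20jt)/M\le21\,t\log_2M/M ,
$$
where we used $j\le1.01\log_2M$. Hence some labeling gives a family of the
required size.
\end{proof}

\begin{remark}
The images take a bounded number of values. By Ramsey's theorem, for large
$n$ there is a daisy whose members are all singular or all have the same
image. Lemma~\ref{lem:images} excludes the second possibility. Thus the
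daisies supplied by Ramsey's theorem, which a random choice could not be
expected to block, lie inside the sparse family $\cB_1$.
\end{remark}

\section{On the Value of $\gamma_v(d,\ell)$}\label{sec:cube}

Applying Theorem~\ref{thm:daisy} in every layer of $Q_n$, with $t=d$ and
$s=\lfloor d/2\rfloor$, already gives $\gamma(d)=O(d^{5/2}2^{-d})$. In this
section we save a factor $\sqrt d$ by using only some of the layers, and we
treat all $v$ and $\ell$ at the same time.

Put $k=v-1$. For a word $x$ and $a\in[k]$, let $W_a(x)$ be the set of
coordinates in which $x$ has the symbol $a$. The \emph{type} of $x$ is
$(|W_1(x)|,\ldots,|W_k(x)|)$. Let $m(\bs)$ be the number of words of length
$d$ and type $\bs=(s_1,\ldots,s_k)$. Such a type is \emph{$R$-central} if
$|s_a-d/v|\le R\sqrt d$ for all $a\in[k]$.

\begin{lemma}\label{lem:types}
For every $v$ and $0<\eta<1/2$ there are positive constants $R,\theta,c$ such
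that the following hold for all large $d$, with
$\Delta=\lceil\theta\sqrt d\,\rceil$.
\begin{itemize}
\item[(a)] In each residue class of $\mathbb{Z}^k$ modulo $\Delta$, the sum of
$m(\bs)$ over the $R$-central types is at least $(1-\eta)v^d/\Delta^k$.
\item[(b)] Every $R$-central type has $m(\bs)\ge c\,v^d/\Delta^k$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $R>1$ with $k/(R-1)^2\le\eta/2$. By Chebyshev's inequality, at least
$(1-\eta/2)v^d$ words have an $(R-1)$-central type.

For large $d$, the $R$-central types are the integer points of a box.
Increasing $s_a$ by one multiplies $m(\bs)$ by $(d-\sum_is_i)/(s_a+1)$. Inside
the box, both numerator and denominator are $d/v+O(\sqrt d)$. Hence there is
a constant $c_1=c_1(v,R)$ such that any two $R$-central types satisfy
\begin{equation}\label{eq:ratio}
m(\bs')\ge m(\bs)\exp\bigl(-c_1\|\bs-\bs'\|_1/\sqrt d\,\bigr).
\end{equation}
Choose $0<\theta\le1$ with $e^{-c_1k\theta}\ge1-\eta/2$.

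Move each $(R-1)$-central type into the given residue class by increasing
each coordinate by at most $\Delta-1\le\theta\sqrt d$. The result is
$R$-central and arises from at most $\Delta^k$ types. By~\eqref{eq:ratio},
the sum in (a) is at least $(1-\eta/2)^2v^d/\Delta^k$, which proves (a).

A residue class contains at most $(2R/\theta+1)^k$ types which are
$R$-central. By (a), one of them has
$m(\bs)\ge\frac12(2R/\theta+1)^{-k}v^d/\Delta^k$. By~\eqref{eq:ratio}, passing
to any other $R$-central type loses a factor of at most $e^{2c_1kR}$. This
proves~(b).
\end{proof}

\begin{lemma}\label{lem:central}
Fix $v$ and $R$, and let $|s-d/v|\le R\sqrt d$. In an $(s,d)$-pattern with
fewer than $d^3$ singular petals, the fraction of bad petals is
$O(d^{-1/2})$, where the implied constant depends only on $v$ and $R$.
\end{lemma}
\begin{proof}
For large $d$, both $s$ and $d-s$ are at least $d/(2v)$, so
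$\binom{s+4}4$ and $\binom{d-s+4}4$ exceed $d^3$. By Lemma~\ref{lem:defect}
the pattern has defect at most $4$. In Lemma~\ref{lem:plotkin} we have
$w\le2R\sqrt d+8$, and hence $\kappa=O(\sqrt d)$. Thus
Lemma~\ref{lem:images} applies with $b=O(\sqrt d)$. Its first term is
$O(d^{-1/2})$. Its second term is exponentially small, since
$\binom ds\ge2^{d/(2v)}$.
\end{proof}

\begin{const}\label{con:cube}
Let a residue class $\rho$ of $\mathbb{Z}^k$ modulo $\Delta$ and a family
$\cH\subseteq\cG^k$ be given. For each $a\in[k]$ and $0\le r\le n$, let
$L_{a,r}$ be an $r$-labeling of $[n]$. Regularity and image of the set
$W_a(x)$ always refer to the labeling $L_{a,|W_a(x)|}$.

Call $x\in\Sigma^n$ \emph{admissible} if its type lies in $\rho$. Let $S_1$
consist of the admissible words $x$ for which some $W_a(x)$ is singular. Let
$S_2$ consist of those remaining admissible words which satisfy
$$
\bigl(h(W_1(x)),\ldots,h(W_k(x))\bigr)\in\cH .
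$$
Put $S=S_1\cup S_2$.
\end{const}

\begin{theorem}\label{thm:small}
For every $v$ and $\eps>0$ there are constants $C_0$ and $d_0$ such that
$$
\gamma_v(n,d,\ell)\le\bigl((1+\eps)\ell+C_0d^2\bigr)v^{-d}
$$
whenever $n\ge d\ge d_0$ and $1\le\ell\le d^3$.
\end{theorem}
\begin{proof}
Choose $0<\eta<1/2$ with $(1+\eta)(1-\eta)^{-3}\le1+\eps$, and take
$R,c,\Delta$ from Lemma~\ref{lem:types}. Put
$$
j=vd,\qquad\lambda=(1-\eta)^{-3}\ell+C_1d^2,\qquad p=\lambda\Delta^kv^{-d},
$$
where the constant $C_1=C_1(v,\eps)$ is chosen below. Throughout, $d$ is large
in terms of $v$ and $\eps$. In particular $p<1$.

\smallskip\noindent\emph{The choice of $\cH$.}
A \emph{test} consists of an $R$-central type $\bs$ and, for each $a\in[k]$,
an $(s_a,d)$-pattern $\Pi_a$ with fewer than $d^3$ singular petals.
By~\eqref{eq:patterns}, the number of tests is at most
$(d+1)^k2^{k(j+d)(2j+d)}\le e^{C_2d^2}$, where $C_2$ depends only on $v$.

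Call a word $z\in\Sigma^d$ of type $\bs$ \emph{good} for the test if $W_a(z)$
is a good petal of $\Pi_a$ for every $a$. Its image is the $k$-tuple of the
images of these petals. The sets $W_a(z)$ determine $z$, so by
Lemma~\ref{lem:images} distinct good words have distinct images. For a uniform
word of type $\bs$, each $W_a(z)$ is a uniform petal. Hence, by
Lemma~\ref{lem:central}, at least $(1-\eta)m(\bs)$ words are good.

Put each member of $\cG^k$ into $\cH$ independently with probability $p$. Say
that $\cH$ \emph{passes} a test if it contains the images of at least
$(1-\eta)^2p\,m(\bs)$ good words. The number of these images in $\cH$ is
binomial, with mean
$$
\mu\ge(1-\eta)p\,m(\bs)\ge c\lambda/2\ge cC_1d^2/2
$$
by Lemma~\ref{lem:types}(b). By Chernoff's inequality~\cite{AS}, this number
is less than $(1-\eta)\mu$ with probability at most $e^{-\eta^2\mu/2}$. Choose
$C_1$ so that $\eta^2cC_1/4=C_2+1$. Then $\cH$ fails some test with
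probability at most $e^{-d^2}$. By Markov's inequality,
\begin{equation}\label{eq:H}
|\cH|\le(1+\eta)p\,|\cG|^k
\end{equation}
holds with probability at least $\eta/(1+\eta)$. We can therefore fix a family
$\cH$ which passes every test and satisfies~\eqref{eq:H}.

\smallskip\noindent\emph{The blocking property.}
We claim that, for every choice of $\rho$ and of the labelings, the set $S$ of
Construction~\ref{con:cube} is an $\ell$-fold $d$-blocking set. Take a subcube
whose set of free coordinates is $Y$, and let $X_a$ be the set of its fixed
coordinates with symbol $a$. We may assume that it has fewer than $\ell$ words
in $S_1$.

Let $\bs$ be an $R$-central type with $(|X_1|+s_1,\ldots,|X_k|+s_k)\in\rho$.
The words of the subcube which have type $\bs$ on $Y$ are admissible. For
$a\in[k]$, consider the $(s_a,d)$-daisy with stem $X_a$ on $Y$, under the
labeling $L_{a,|X_a|+s_a}$. Each of its members equals $W_a(x)$ for one of
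these words $x$, and different members come from different words. Hence
fewer than $\ell\le d^3$ members are singular. Since $\binom d{s_a}>d^3$, some
member is regular, and Lemma~\ref{lem:pattern} gives a pattern $\Pi_a$.

These patterns, together with $\bs$, form a test. Since $\cH$ passes it, $S_2$
contains at least $(1-\eta)^2p\,m(\bs)$ words of the subcube with type $\bs$
on $Y$. The types $\bs$ under consideration are the $R$-central types in one
residue class. By Lemma~\ref{lem:types}(a), the subcube has at least
$$
(1-\eta)^3p\,v^d/\Delta^k=(1-\eta)^3\lambda\ge\ell
$$
words in $S_2$, as claimed.

\smallskip\noindent\emph{The size.}
Choose $\rho$ so that at most $v^n/\Delta^k$ words are admissible, and take
independent random labelings. By Lemma~\ref{lem:label} and~\eqref{eq:H}, an
admissible word lies in $S$ with probability at most $k2^{1-j}+(1+\eta)p$.
Since $2^{-j}\le v^{-d}$, some choice of labelings gives a set $S$ of density
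at most $(2k+(1+\eta)\lambda)v^{-d}$. The theorem follows with $C_0=2k+2C_1$.
\end{proof}

To remove the restriction $\ell\le d^3$, we split each subcube into smaller
ones.

\begin{theorem}\label{thm:main}
For every $v\ge2$ and $\eps>0$ there is a constant $C$ such that
$$
\gamma_v(n,d,\ell)\le\bigl((1+\eps)\ell+Cd^2\bigr)v^{-d}
$$
for all $n\ge d\ge1$ and $1\le\ell\le v^d$.
\end{theorem}
\begin{proof}
It suffices to prove the bound with $2\eps$ in place of $\eps$. Take $C_0$ and
$d_0$ from Theorem~\ref{thm:small}, and choose $d_1\ge d_0$ such that
$1+\eps+C_0m^2\le\eps m^3/v$ for all $m\ge d_1$. For bounded $d$ we may take
all of $\Sigma^n$ and enlarge $C$. So assume that $d$ is large. By
Theorem~\ref{thm:small} we may also assume $\ell>d^3$. Put
$\alpha=\ell v^{-d}$ and $\alpha_0=d_1^3v^{-d_1}$. We will find an
$\ell$-fold $d$-blocking set of density at most $(1+2\eps)\alpha$.

Suppose first that $\alpha\le\alpha_0$. Let $m$ be the largest integer in
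$[d_1,d]$ with $\alpha\le m^3v^{-m}$. Since $\ell>d^3$ we have $m<d$, and
therefore $\alpha>m^3v^{-m-1}$. Put $\ell'=\lceil\alpha v^m\rceil\le m^3$.
Theorem~\ref{thm:small} gives an $\ell'$-fold $m$-blocking set of density at
most
$$
(1+\eps)\alpha+(1+\eps+C_0m^2)v^{-m}\le(1+2\eps)\alpha .
$$
A $d$-dimensional subcube is a disjoint union of $v^{d-m}$ subcubes of
dimension $m$. So it contains at least $v^{d-m}\ell'\ge\ell$ words of this
set.

Suppose now that $\alpha>\alpha_0$, and let $g=\lceil1/(\eps\alpha_0)\rceil$,
which is a constant. The number of ones in a uniform word of length $d$
becomes equidistributed modulo $g$ as $d\to\infty$. For large $d$, every
residue therefore has probability at least $1/((1+\eps)g)$. Choose the
$\min\{g,\lceil(1+\eps)\alpha g\rceil\}$ residues which are least frequent as
values of $|W_1(x)|$ on $\Sigma^n$, and take all words with these residues.
This set has density at most $(1+\eps)\alpha+1/g\le(1+2\eps)\alpha$, and it
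has at least $\alpha v^d=\ell$ words in every $d$-dimensional subcube.
\end{proof}

\subsection{Consequences for the asymptotic densities}

Theorems~\ref{thm:count} and~\ref{thm:main} give~\eqref{eq:main}. The case
$\ell=1$ settles the exponential order of both Tur\'an problems in the
hypercube.

\begin{cor}\label{cor:order}
$\gamma(d)=O(d^22^{-d})$ and $\gamma^e(d)=O(d^22^{-d})$. Consequently,
$$
\lim_{d\to\infty}\gamma(d)^{1/d}=\lim_{d\to\infty}\gamma^e(d)^{1/d}=\frac12 .
$$
\end{cor}
\begin{proof}
Only the upper bound for edges needs an argument. Let $S$ be a $d$-blocking
set in $Q_n$. The edges incident with $S$ include an edge of every
$d$-dimensional subcube, and they form a fraction at most $2|S|/2^n$ of all
edges. Hence $\gamma^e(d)\le2\gamma(d)$.
\end{proof}

In the language of covering arrays, the same case reads as follows.

\begin{cor}
For every $v$ there is a constant $C$ such that, for all $n>d\ge1$, there is a
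$v$-ary covering array with $n$ columns, strength $n-d$, and at most
$Cd^2v^{n-d}$ rows.
\end{cor}

When $\ell$ is large compared with $d^2$, the counting bound is asymptotically
exact.

\begin{cor}\label{cor:exact}
Fix $v$. If $d\to\infty$, $\ell\le v^d$ and $\ell/d^2\to\infty$, then
$\gamma_v(d,\ell)=(1+o(1))\,\ell v^{-d}$.
\end{cor}

\section{Table}\label{sec:table}

The table summarizes the resulting bounds. The alphabet size $v$ is fixed,
and the last row is uniform in $r$. In the first two rows, the upper bound
which follows from Theorem~\ref{thm:Alon} is $2^{-d/2}d^{O(1)}$.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l||c|c|}
\hline
quantity & lower bound & upper bound\\
\hline\hline
$\gamma(d)$ & ${}^a\,\Omega(2^{-d}\log d)$ & ${}^m\,O(d^22^{-d})$\\
$\gamma^e(d)$ & ${}^a\,\Omega(2^{-d}d^{-1}\log d)$ & ${}^m\,O(d^22^{-d})$\\
$\gamma_v(d,1)$ & ${}^c\,v^{-d}$ & ${}^m\,O(d^2v^{-d})$\\
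$\gamma_v(d,\ell)$, \ $\ell/d^2\to\infty$ & ${}^c\,\ell v^{-d}$ &
${}^m\,(1+o(1))\,\ell v^{-d}$\\
$\beta_r(s,2s)$ & ${}^c\,\binom{2s}s^{-1}$ & ${}^d\,O(s^2)\binom{2s}s^{-1}$\\
\hline
\end{tabular}
\end{center}

\begin{itemize}
\item $a$: Alon, Krech and Szab\'o (Theorem~\ref{thm:AKS}).
\item $c$: the counting bound (Theorem~\ref{thm:count}).
\item $d$: the construction for daisies (Theorem~\ref{thm:daisy}).
\item $m$: Theorem~\ref{thm:main} and its corollaries.
\end{itemize}

\section{Conclusion and Open Problems}\label{sec:conclusion}

Subcubes and daisies can be blocked within a polynomial factor of the counting
bound, however large the ambient cube or the stem. This determines the
exponential order of $\gamma(d)$ and $\gamma^e(d)$, and the asymptotic value
of $\gamma_v(d,\ell)$ when $\ell/d^2\to\infty$. It does not determine the
polynomial factor for $\ell=1$. We leave the following questions.

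\begin{enumerate}
\item The order of $2^d\gamma(d)$ lies between $\log d$ and $d^2$. What is it?
Our factor $d^2$ is the logarithm of the number of patterns.

\item The family $\cH$ was chosen at random, whereas the lifted codes
in~\cite{Etz} are algebraic. Can an algebraic choice of $\cH$, perhaps from
cosets of a rank-metric code, avoid the union bound over patterns?

\item Averaging over stems gives $\beta_r(s,t)\ge\beta_s(s,t)$. For fixed
$s\ge100$ and $t\to\infty$, de Caen's bound and Theorem~\ref{thm:daisy}
therefore place $\sup_r\beta_r(s,t)$ between the orders $t^{1-s}$ and
$t^{1-s}\log t$. Is the logarithm needed? What happens for small $s$?

\item Our estimates are useful only for large $d$. For which small $d$ does
Construction~\ref{con:daisy}, with a carefully chosen $\cH$, improve on the
use of singular sets alone?
\end{enumerate}

\end{document}
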